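\documentclass[a4paper,10pt]{amsart}
\usepackage{amsfonts, amssymb, amsthm, amsmath}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\numberwithin{thm}{section}
\def\pf{\noindent\emph{Proof: }}
\def\stop{\hfill$\square$\medskip}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\FO}{\mathrm{FO}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\itg}{\mathrm{int}}
\newcommand{\Q}{\mathbb Q}
\providecommand{\abs}[1]{\left\lvert #1\right\rvert}
\DeclareMathOperator{\Hom}{Hom}

\title[Gromov--Witten invariants from integral counts]{Gromov--Witten invariants from integral counts of pseudo-holomorphic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

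\begin{abstract}
Fukaya and Ono's integer invariants count only the curves which have no automorphisms. We prove that these integers nevertheless determine the rational Gromov--Witten invariants of every compact symplectic manifold, in every genus, by an explicit formula. We also show that the rational virtual class decomposes into the integral classes of the isotropy strata, capped with universal characteristic classes.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A normally complex perturbation of the $\bar\partial$ equation sorts the curves in a compact symplectic manifold $(X,\omega)$ by their automorphism groups, and the curves with no automorphisms can then be counted with integer weights. This idea is due to Fukaya and Ono \cite{FO}. It was carried out by Parker \cite{P}, and then by Bai and Xu \cite{BX}, whose construction we use. For each genus $g$, number of marked points $k$ and class $\beta\in H_2(X;\mathbb Z)$, the outcome is a symplectic deformation invariant
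\[\FO_{g,k,\beta}\in H_*(\Mbar_{g,k}\times X^k;\mathbb Z)\]
of the same dimension as the rational Gromov--Witten class $\GW_{g,k,\beta}$. (When $2g-2+k\leq0$, read $\Mbar_{g,k}$ as a point.)

How much is lost by discarding the curves with automorphisms? In \cite[Section 6.5]{P}, Parker suggested that Gromov--Witten invariants could be rebuilt from \emph{all} the strata of the perturbed moduli space, together with some bundle data on each stratum. Bai and Xu raise the same question in \cite[Section 1.1]{BX}. We shall prove that such a reconstruction exists. We shall then prove something stronger: the classes $\FO$ suffice, with no other strata and no bundle data.

Deform and rescale $\omega$ so that its class is integral, and suppose that $\omega(\beta)>0$. In genus zero, our result says that
\begin{equation}\label{genus0}
\GW_{0,\beta}(\alpha_1,\dotsc,\alpha_k)=\lim_{n\to\infty}\frac{\FO_{0,\beta}(\alpha_1,\dotsc,\alpha_k,\overbrace{\omega,\dotsc,\omega}^{n})}{\omega(\beta)^n}
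\end{equation}
for all $\alpha_i\in H^*(X;\mathbb Z)$.

For the general statement, suppose that $g=0$ or $2g-2+k>0$. Define a class $\lambda\in H^2(\Mbar_{g,k+1}\times X^{k+1};\Q)$ and a positive integer $a$ by
\[\begin{array}{lll}
\lambda:=\omega, & a:=\omega(\beta) &\text{if }g=0,\\[2pt]
\lambda:=\omega+\psi_{k+1},\quad & a:=\omega(\beta)+2g-2+k\quad &\text{if }g>0,
\end{array}\]
where $\omega$ is pulled back from the last copy of $X$, and $\psi_{k+1}$ is the cotangent line class at the last marked point. On $\Mbar_{g,k+n}\times X^{k+n}$, call the last $n$ marked points \emph{extra}. Let $\lambda_i$ be the pullback of $\lambda$ under the map which forgets all extra points but the $i$th, and let $\varpi$ forget all the extra points. Define
\[I_n:=\varpi_*\left(\lambda_1\dotsb\lambda_n\cap\FO_{g,k+n,\beta}\right)\in H_*(\Mbar_{g,k}\times X^k;\Q).\]

One more integer is needed. Fix a compatible almost complex structure $J$. Let $u$ be a $J$-holomorphic stable map of type $(g,k,\beta)$, and let $G$ be a nontrivial group of automorphisms of $u$. Define $2r(u,G)$ to be the index of the $G$-invariant part of the linearized problem at $u$ (including variations of the domain), minus the index of the whole problem. By compactness, $r(u,G)$ takes finitely many values. Let $r\geq-1$ be any integer upper bound for them.

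\begin{thm}\label{main}
There are classes $y_{b,t}\in H_*(\Mbar_{g,k}\times X^k;\Q)$ so that for all $n\geq0$,
\begin{equation}\label{expansion}
I_n=a^n\,\GW_{g,k,\beta}+\sum_{b=0}^{a-1}\sum_{t=0}^{r}\binom nt b^{\,n-t}\,y_{b,t}\ .
\end{equation}
The only $b$ which contribute are the degrees of $\lambda$ on the union of the components of $u$ fixed pointwise by $G$, for $(u,G)$ as above. In particular
\[\GW_{g,k,\beta}=\lim_{n\to\infty}a^{-n}I_n\ ,\]
and if $\prod_{b=0}^{a-1}(x-b)^{r+1}=\sum_n p_nx^n$, then
\begin{equation}\label{finite}
\GW_{g,k,\beta}=\frac1{(a!)^{r+1}}\sum_{n=0}^{a(r+1)}p_nI_n\ .
\end{equation}
\end{thm}

Here $0^0=1$, and terms with $t>n$ are zero. The excluded case $(g,k)=(1,0)$ follows from the case $(1,1)$ by the divisor equation for $\GW$. So every Gromov--Witten class with $\beta\neq0$ is determined by finitely many of the integral classes.

\subsection{Outline of the proof}

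The moduli space of stable maps is the zero set of a section of a vector bundle over an orbifold. Call such data a derived orbifold $D$. It has a rational virtual class $[D]^\vir$, and an integral class $[D]^\itg$ counting points with no automorphisms. For each isotropy type $\gamma$, there is also the rational virtual class $[D^\gamma]^\vir$ of the corresponding fixed locus, and the integral class $[D_\gamma]^\itg$ of the corresponding stratum. In section \ref{universal section} we use a bordism argument to prove that
\[[D]^\itg=\sum_\gamma\iota_*\left(Q_\gamma\cap[D^\gamma]^\vir\right)\qquad\text{and}\qquad[D]^\vir=\sum_\gamma\iota_*\left(P_\gamma\cap[D_\gamma]^\itg\right),\]
where $Q_\gamma$ and $P_\gamma$ are characteristic classes which depend only on $\gamma$. The second formula is the reconstruction that Parker proposed.

Theorem \ref{main} comes from the first formula, applied after adding $n$ extra points. In the term for the trivial group, each extra point may be anywhere on the curve, and contributes a factor of $a$. In the term for a nontrivial group $G$, each extra point must be fixed by $G$. Most of these points lie on components fixed pointwise by $G$, and $\lambda$ has degree $b<a$ on those components. A dimension count shows that at most $r$ points can do anything else. We never need to know the classes $Q_\gamma$ explicitly.

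\subsection{Example: double covers of a rigid sphere}

Let $X$ be $\mathbb P^3$ blown up at two points, with $[\omega]=3H-E_1-E_2$, and let $L$ be the strict transform of the line through the two points. Then $\omega(L)=1$, and $L$ has normal bundle $\mathcal O(-1)^{\oplus2}$. It is the only irreducible curve on which both nef classes $H-E_i$ vanish. Take $g=k=0$ and $\beta=2[L]$. The moduli space consists of the double covers of $L$, and $\GW_{0,0,\beta}=1/8$ by the multiple cover formula \cite{V}. (As $X$ is toric, its symplectic and algebraic invariants agree \cite{H}.)

Each double cover has automorphism group $\mathbb Z/2$, and no component is fixed pointwise, so only $b=0$ contributes. The involution acts trivially on the two dimensional complex space of deformations, and by $-1$ on the two dimensional complex space of obstructions, so we may take $r=2$. Theorem \ref{main} gives
\[I_n=2^{n-3}\qquad\text{for all }n\geq3.\]
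As $I_2$ is an integer, it is not $1/2$, so $y_{0,2}\neq0$. The bound $t\leq r$ in equation (\ref{expansion}) is therefore attained. Also $I_3\neq2I_2$, so the integer invariants do not obey the divisor equation, as Bai and Xu anticipated.

\subsection{Comparison to earlier work}

Parker's invariants $n_{g,\beta}$ are defined by perturbing before marked points are added. He notes in \cite[Section 5]{P} that perturbing with labeled marked points gives different invariants, and that those are the ones Fukaya and Ono proposed. It is the labeled version which appears in Theorem \ref{main}. We work throughout with global Kuranishi charts as in \cite{BX}, and do not compare these with Parker's embedded Kuranishi structures.

Since \cite{P}, Bai and Xu have defined integral classes for all strata \cite{BX}, Abouzaid and Bai have lifted the construction to complex bordism \cite{AB}, and Xu has used similar perturbations to define reduced invariants in all genera \cite{X}. A decomposition of the rational class by isotropy type is listed as future work in \cite{BX}. We know of no earlier proof of such a decomposition, and no earlier result recovering Gromov--Witten invariants from the classes $\FO$.

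The method of section \ref{universal section} is Conner and Floyd's fixed point sequence \cite{CF}, adapted to the bordism of derived orbifolds studied by Joyce \cite{J} and Pardon \cite{Pa}. Marking the intersections of a curve with a divisor in order to kill its automorphisms is the idea behind the work of Cieliebak and Mohnke \cite{CM}. Claim \ref{divisor claim} is the usual calculation behind the divisor equation for descendants.

\section{Derived orbifolds and their fixed loci}

The (co)homology of an orbifold will mean that of its underlying space, with rational coefficients unless we say otherwise. Write $G_x$ for the isotropy group of $x$. The \emph{moving part} of a representation is the sum of its nontrivial isotypic components.

\begin{defn}
A normally complex structure on an orbifold $U$ is a $G_x$-invariant complex structure on the moving part of each $T_xU$, so that in any chart and for any subgroup $H$, the induced complex structures on the $H$-moving parts vary smoothly along the fixed locus of $H$.

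A derived orbifold $D=(U,E,s)$ is an effective, oriented, normally complex orbifold $U$, a complex vector bundle $E$ over $U$, and a continuous section $s$ with compact zero set. Its dimension is $\dim U-\operatorname{rank}_{\mathbb R}E$. A derived orbifold over a space $Y$ also has a continuous map $f:U\to Y$. A bordism is the same data on an orbifold with boundary, with everything a product on a collar.
\end{defn}

Homotopies of $f$, of the normally complex structure, or of $s$ with compact total zero set give bordisms. So does shrinking $U$ to an open neighborhood $U'$ of $s^{-1}(0)$: use $(U\times[0,\frac12))\cup(U'\times[0,1])$. In particular, we may always arrange that the orders of the isotropy groups are bounded.

\subsection{Isotropy types}

\begin{defn}
A type is an isomorphism class of triples $\gamma=(G,V,W)$, where $G$ is a finite group, and $V$ and $W$ are unitary representations with $V$ faithful and $V^G=0$. Define
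\[r_\gamma:=\dim_{\mathbb C}W-\dim_{\mathbb C}W^G-\dim_{\mathbb C}V,\]
and let $A_\gamma$ be the normalizer of $G$ in $U(V)\times U(W)$.
\end{defn}

A pair $(x,H)$ with $x\in U$ and $H\leq G_x$ has a type, given by $H$, the $H$-moving part of $T_xU$, and $E_x$. The pairs of type $\gamma$ form a (non-effective) orbifold $U^\gamma$, which in a chart is a disjoint union of fixed loci. Forgetting $H$ gives a proper, finite-to-one immersion $\iota:U^\gamma\to U$. Let $U_\gamma\subset U^\gamma$ be the open subset where $H=G_x$. This is the usual isotropy stratum in $U$.

The normal bundle $\mathcal V$ of $\iota$ is complex, so $U^\gamma$ is oriented. Choose Hermitian metrics. The pairs of unitary isomorphisms $V\to\mathcal V_{(x,H)}$ and $W\to E_x$ which carry $G$ onto $H$ form a principal $A_\gamma$-bundle over $U^\gamma$, which we call the frame bundle. So each class $Q\in H^*(BA_\gamma)$ defines a class in $H^*(U^\gamma)$, which we also call $Q$.

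\begin{remark}\label{chern remark}
If $H$ is identified with $G$ in a locally constant way, then the structure group reduces to the centralizer of $G$, which is a product of unitary groups. Then $Q$ becomes a polynomial in the Chern classes of the multiplicity bundles $\Hom_G(\rho,\mathcal V)$ and $\Hom_G(\rho,E)$, for $\rho$ irreducible. Given a class $Q_\gamma$ for each type, the polynomial depends only on $G$ and the ranks of these bundles.
\end{remark}

\subsection{Rational and integral classes}

Over $U^\gamma$, the section $s$ takes values in the invariant subbundle $E^H$. The pullback of the Thom class of $E^H$ by $s$ has compact support. Capping it with the orbifold fundamental class defines
\[[D^\gamma]^\vir\in H_{\dim D+2r_\gamma}(U^\gamma).\]
For the trivial group, this is the usual rational virtual class $[D]^\vir$.

The integral classes come from the following theorem, which is all that we use about normally complex perturbations.

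\begin{thm}[Bai and Xu {\cite[Theorem 1.1 and Section 5]{BX}}]\label{BX}
Every derived orbifold has sections $S$, called FOP transverse, which are $C^0$-close to $s$, have compact zero set, and have the following properties.
\begin{enumerate}
\item On each $U_\gamma$, $S$ is a transverse section of the invariant subbundle. So $\mathcal N_\gamma:=S^{-1}(0)\cap U_\gamma$ is an oriented manifold of dimension $\dim D+2r_\gamma$.
\item $S^{-1}(0)$ is a Thom--Mather stratified space in which each $\mathcal N_\gamma$ is a union of strata, and the dimensions of adjacent strata differ by at least $2$.
\item Such sections on the boundary of a bordism extend over the bordism. For any manifold $M$, the pullback of $S$ to $M\times U$ is FOP transverse.
\item FOP transversality is preserved by stabilization, that is, by replacing $U$ with the total space of a complex vector bundle $E'$, replacing $E$ with $E\oplus E'$, and adding the tautological section.
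\end{enumerate}
\end{thm}

Consider the closure of $\mathcal N_\gamma$ in $U^\gamma$. It is compact. The added points map by a closed, finite-to-one map into the frontier of $\mathcal N_\gamma$ in $U$, so they form a set of dimension at most $\dim\mathcal N_\gamma-2$. The fundamental class of $\mathcal N_\gamma$ therefore extends uniquely over this closure, and defines
\[[D_\gamma]^\itg\in H_{\dim D+2r_\gamma}(U^\gamma;\mathbb Z).\]
The same argument on a bordism shows that this class does not depend on $S$. For the trivial group, write it as $[D]^\itg$. The class $[D]^\itg$ is unchanged by stabilization.

\begin{defn}
A natural class of degree $h$ assigns $\Phi(D)\in H_{\dim D+h}(U)$ to each derived orbifold, so that
\begin{itemize}
\item for every $Y$, $f_*\Phi(D)\in H_*(Y)$ is additive under disjoint union and invariant under bordism over $Y$,
\item and $\Phi(M\times D)=[M]\times\Phi(D)$ for every closed oriented manifold $M$.
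\end{itemize}
\end{defn}

For any homogeneous $Q\in H^*(BA_\gamma)$, both $\iota_*(Q\cap[D^\gamma]^\vir)$ and $\iota_*(Q\cap[D_\gamma]^\itg)$ are natural classes. This is because the fixed loci, their frame bundles, the Thom classes and the sections $S$ all extend over bordisms and pull back to products.

\section{Universal formulas for virtual classes}\label{universal section}

\subsection{Bordism with bounded isotropy}

Let $\Omega^m_d(Y)$ be the bordism group of $d$-dimensional derived orbifolds over $Y$, where all isotropy groups, including those in bordisms, have order at most $m$. So $\Omega^0_d(Y)=0$. Write $\Omega^{SO}$ for oriented bordism of manifolds.

Let $D$ represent a class in $\Omega^m_d(Y)$, and let $\gamma=(G,V,W)$ have $\abs G=m$. Then $U^\gamma=U_\gamma$ is closed in $U$, and its underlying space is a manifold to which $E^G$ descends. After a small homotopy, $s$ is transverse on $U_\gamma$, and its zero set there is a closed oriented manifold $F_\gamma$ of dimension $d+2r_\gamma$. Frames modulo the isotropy group form a principal bundle over $F_\gamma$ with group $\bar A_\gamma:=A_\gamma/G$. This defines the \emph{fixed data} homomorphism
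\[\varphi:\Omega^m_d(Y)\longrightarrow\bigoplus_{\abs G=m}\Omega^{SO}_{d+2r_\gamma}(Y\times B\bar A_\gamma).\]
Note that $H^*(B\bar A_\gamma)=H^*(BA_\gamma)$, because we use rational coefficients.

In the other direction, let $P\to F$ be a principal $\bar A_\gamma$-bundle over a compact oriented manifold with a map to $Y$. Consider the \emph{model}
\[\left[(P\times V\times W^G)/A_\gamma\right]\ni(p,v,w),\]
with the vector bundle associated to $W$, the section $(p,v,w)\mapsto w$, and the normally complex structure given by $V$. Define
\[\mathbb D(F):=\{\abs v\leq1,\ \abs w<1\},\qquad\mathbb S(F):=\{\abs v=1,\ \abs w<1\}.\]
Both have compact zero set. As $V^G=0$, the isotropy groups of $\mathbb S(F)$ have order less than $m$. The construction applies to bordisms of $F$, so $F\mapsto\mathbb S(F)$ defines a homomorphism $\partial$ from the target of $\varphi$ to $\Omega^{m-1}_{d-1}(Y)$.

\begin{lemma}\label{exact}
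The kernel of $\partial$ is contained in the image of $\varphi$. The kernel of $\varphi$ is the image of $\Omega^{m-1}_d(Y)$.
\end{lemma}

\pf
If $\mathbb S(F)$ bounds with isotropy of order less than $m$, glue the bounding derived orbifold to $\mathbb D(F)$. The result has fixed data $F$. This proves the first statement.

Clearly $\varphi$ vanishes on the image of $\Omega^{m-1}_d(Y)$. Suppose that $\varphi(D)=0$. The loci $U_\gamma$ with $\abs G=m$ are disjoint, so we may treat them one at a time. Let $F=F_\gamma$. By transversality, the normal bundle of $F$ in $U_\gamma$ is $E^G$. Use tubular neighborhoods of $F$ in $U_\gamma$ and of $U_\gamma$ in $U$, and rescale the metrics. This identifies a neighborhood of $F$ with the subset $\{\abs v<3,\abs w<3\}$ of the model, and $E$ with the model bundle, so that $s(0,w)=w$.

Let $\chi$ be a cutoff function with compact support in this neighborhood, equal to $1$ where $\abs v\leq2$ and $\abs w\leq2$. For $t\in[0,1]$, set $\tau:=1-t\chi$, and make the following three homotopies.
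\begin{itemize}
\item Replace $s$ by $\tau s+(1-\tau)w$. This does not change $s$ on $U_\gamma$, and the zero set stays compact.
\item Replace $f(v,w)$ by $f(\tau v,\tau w)$.
\item Replace the normally complex structure at $(v,w)$ by the one at $(\tau v,\tau w)$. This makes sense because for $H\leq G_v$, the $H$-moving part of the tangent space at both points is the $H$-moving part of the fiber $V$.
\end{itemize}
Now all the data agree with the model where $\abs v\leq2$ and $\abs w\leq2$. Remove from $U$ the closed sets $\{\abs v\leq2,\abs w=1\}$ and $U_\gamma\setminus\{v=0,\abs w<1\}$, neither of which meets the zero set. Then $\mathbb D(F)$ is a closed subset of $U$ with frontier $\mathbb S(F)$, and
\[D=\mathbb D(F)\cup_{\mathbb S(F)}D^\circ,\]
where $D^\circ$ has no points of type $\gamma$.

By assumption, $F$ is the boundary of some $F'$ over $Y\times B\bar A_\gamma$. Attach $\mathbb D(F')$ to $D\times[0,1]$ along $\mathbb D(F)\times\{1\}$, and smooth the corners. The result is a bordism from $D$ to $\mathbb S(F')\cup D^\circ$, which has no points of type $\gamma$. After doing this for each $\gamma$, all isotropy groups have order less than $m$.
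\stop

We recall what we need from Thom's calculation of rational bordism; see \cite{CF}. For a compact Lie group $A$, the homology $H_*(BA)$ is concentrated in even degrees, and has a basis represented by closed oriented manifolds $F_\mu\to BA$. The group $\Omega^{SO}_*(Y\times BA)\otimes\Q$ is spanned by the products $M\times F_\mu$, where $M$ is a closed oriented manifold over $Y$. As $\Omega_*^{SO}(\mathrm{pt})\otimes\Q$ is concentrated in even degrees, so is $\Omega_*^{SO}(BA)\otimes\Q$.

\begin{lemma}\label{generators}
For each type $\gamma$ with $\abs G=m$, there are closed oriented manifolds $F_{\gamma,\mu}$ representing a basis of $H_*(B\bar A_\gamma)$, and classes $D_{\gamma,\mu}\in\Omega^m_*(\mathrm{pt})$ with $\varphi(D_{\gamma,\mu})=F_{\gamma,\mu}$. For any $Y$, the group $\Omega^m_*(Y)\otimes\Q$ is spanned by the image of $\Omega^{m-1}_*(Y)$ and the products $M\times D_{\gamma,\mu}$, where $M$ is a closed oriented manifold over $Y$.
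\end{lemma}

\pf
For $d$ odd and $Y$ a point, the target of $\varphi$ vanishes rationally. By Lemma \ref{exact} and induction on $m$, we have $\Omega^m_d(\mathrm{pt})\otimes\Q=0$ for all odd $d$.

Choose manifolds $F_{\gamma,\mu}$ representing a basis. They have even dimension, so $\mathbb S(F_{\gamma,\mu})$ has odd dimension, and $\partial F_{\gamma,\mu}$ is torsion. Replace $F_{\gamma,\mu}$ by a multiple so that $\partial F_{\gamma,\mu}=0$. Then Lemma \ref{exact} provides $D_{\gamma,\mu}$. The classes $\varphi(M\times D_{\gamma,\mu})=M\times F_{\gamma,\mu}$ span the target of $\varphi$ rationally, so the last statement also follows from Lemma \ref{exact}.
\stop

\subsection{Decomposition by isotropy type}

\begin{thm}\label{decomposition}
Let $\Phi$ be a natural class of degree $h$. Let $\Psi_\gamma(D)$ be either $[D^\gamma]^\vir$ for all $\gamma$, or $[D_\gamma]^\itg$ for all $\gamma$. Then there are unique classes $Q_\gamma\in H^{2r_\gamma-h}(BA_\gamma)$ so that for every derived orbifold $D$,
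\[\Phi(D)=\sum_\gamma\iota_*\left(Q_\gamma\cap\Psi_\gamma(D)\right).\]
\end{thm}

\pf
The sum is finite because zero sets are compact. Each term is a natural class of degree $h$. If $\abs G=m$, the term for $\gamma$ vanishes on $\Omega^{m-1}_*(Y)$. On $\Omega^m_*(Y)$ it depends only on the fixed data:
\begin{equation}\label{top term}
f_*\iota_*\left(Q_\gamma\cap\Psi_\gamma(D)\right)=\kappa\,f_*\left(Q_\gamma\cap[F_\gamma]\right),
\end{equation}
where $\kappa=1/m$ for the rational classes, and $\kappa=1$ for the integral classes.

Suppose that $Q_\gamma$ has been chosen for all types with $\abs G<m$, and let $\Phi'$ be $\Phi$ minus the terms for those types. Assume by induction that $f_*\Phi'$ vanishes on $\Omega_*^{m-1}(Y)$ for all $Y$. Let $\abs G=m$. The manifolds $F_{\gamma,\mu}$ of dimension $2r_\gamma-h$ give a basis of $H_{2r_\gamma-h}(B\bar A_\gamma)$, and for these, $\Phi'(D_{\gamma,\mu})$ is a zero dimensional class. Define $Q_\gamma$ by
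\[\kappa\int_{F_{\gamma,\mu}}Q_\gamma=\deg\Phi'(D_{\gamma,\mu}).\]
By equation (\ref{top term}), this choice is forced, which proves uniqueness.

Let $\Phi''$ be $\Phi'$ minus the terms with $\abs G=m$. Then $f_*\Phi''$ still vanishes on $\Omega^{m-1}_*(Y)$. The image of $\Phi''(D_{\gamma,\mu})$ in the homology of a point is zero for every $\mu$: in degree zero by our choice, and in other degrees trivially. The map from $M\times D_{\gamma,\mu}$ to $Y$ factors through $M$, and $\Phi''(M\times D_{\gamma,\mu})=[M]\times\Phi''(D_{\gamma,\mu})$, so $f_*\Phi''$ vanishes on these products. By Lemma \ref{generators}, it vanishes on $\Omega^m_*(Y)$. This completes the induction.

Finally, given $D$, take $Y=U$ with $f$ the identity, and shrink $U$ so that its isotropy groups have bounded order.
\stop

\begin{cor}\label{both}
There are unique classes $Q_\gamma,P_\gamma\in H^{2r_\gamma}(BA_\gamma)$ so that for every derived orbifold $D$,
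\begin{align}
[D]^\itg&=\sum_\gamma\iota_*\left(Q_\gamma\cap[D^\gamma]^\vir\right),\label{int formula}\\
[D]^\vir&=\sum_\gamma\iota_*\left(P_\gamma\cap[D_\gamma]^\itg\right).\label{vir formula}
\end{align}
When $G$ is trivial, $Q_\gamma=P_\gamma=1$.
\end{cor}

\pf
Apply Theorem \ref{decomposition} to $[D]^\itg$ and to $[D]^\vir$. When $U$ is a manifold, both are the fundamental class of the zero set of a transverse section, so the step $m=1$ of the proof gives the class $1$.
\stop

\section{Finite group actions on families of curves}

\subsection{Kuranishi charts with extra points}

Fix $(g,k,\beta)$ as in the introduction. We use the global Kuranishi charts of Hirschi and Swaminathan \cite{HS}, which extend the genus zero charts of Abouzaid, McLean and Smith \cite{AMS1}; see also \cite{AMS2}. For their smoothing and stable complex structure, see \cite[Section 4]{AMS1} and \cite[Section 6]{BX}. We need the following facts about these charts.

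\begin{enumerate}
\item[(K1)] There are complex manifolds $B_n$, $n\geq0$, on which a compact Lie group $K$ acts holomorphically. The manifold $B_n$ consists of the genus $g$ stable maps to a fixed projective space, with $k+n$ marked points, whose underlying unmarked map lies in a fixed open set of unobstructed embedded curves. Forgetting the last point makes $\pi:B_{n+1}\to B_n$ the universal curve. Near any node, $\pi$ has the form $(x,y,w)\mapsto(xy,w)$.
\item[(K2)] There is a topological $K$-manifold $T_0$ with finite stabilizers and an equivariant map to $B_0$, which is locally an equivariant product projection. It carries an equivariant complex vector bundle $E$ and section $s$. Pull these back to
\[T_n:=T_0\times_{B_0}B_n\ .\]
The quotient by $K$ of the zero set in $T_n$ is the moduli space of stable maps of type $(g,k+n,\beta)$, and the stabilizers are the automorphism groups. Evaluation and stabilization of the domain extend to continuous invariant maps $T_n\to\Mbar_{g,k+n}\times X^{k+n}$, compatible with forgetting points.
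\item[(K3)] After stabilizing by a complex representation of $K$, $T_n$ has a smooth structure so that $D_n:=([T_n/K],E,s)$ is a derived orbifold. Its orientation and normally complex structure come from a stable complex structure on the tangent bundle, whose class is $TB_n$ plus a class pulled back from $T_0$. At a zero of $s$, the tangent space minus $E$ is the equivariant index of the linearized problem.
\end{enumerate}

By definition, $\GW_{g,k+n,\beta}$ and $\FO_{g,k+n,\beta}$ are the pushforwards of $[D_n]^\vir$ and $[D_n]^\itg$. The representation in (K3) may depend on $n$, but it may be enlarged without changing these classes. So one representation serves for any finite set of $n$. We shall only use that the maps $T_n\to T_0$ are continuous.

\subsection{Fixed points in the universal curve}

Let $G\leq K$ be finite. It acts on the curve $C_z$ over each $z\in B_n^G$. Let $\Sigma\subset B_{n+1}^G$ be the union of the irreducible components of these curves which $G$ fixes pointwise, and let $R:=B_{n+1}^G\setminus\Sigma$. Call a node an \emph{attaching point} if exactly one of its branches lies in $\Sigma$.

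\begin{lemma}\label{fixed curve}
\begin{enumerate}
\item $\Sigma$ and $R$ are open and closed in $B_{n+1}^G$. The map $\Sigma\to B_n^G$ is a proper family of nodal curves, which may be disconnected or empty. The map $R\to B_n^G$ is proper with finite fibers.
\item The attaching points form a smooth divisor $\sigma\subset\Sigma$, which is a finite cover of $B_n^G$, and avoids the nodes of the fibers of $\Sigma$.
\item Along $\Sigma$, the derivative of $\pi$ is an injective map of sheaves from the moving part of $TB_{n+1}$ to the moving part of $\pi^*TB_n$. Its cokernel is the line bundle on $\sigma$ given by the tensor product of the tangent lines to the two branches.
\end{enumerate}
\end{lemma}

\pf
We check the statements near each fixed point $p$, using coordinates in which $G$ acts linearly.

If $p$ is a smooth point of its fiber, $\pi$ has the form $(x,w)\mapsto w$, and $G$ acts on $x$ by a character. If the character is nontrivial, the nearby fixed points have $x=0$ and lie in $R$. If it is trivial, they lie in $\Sigma$, which is smooth over $B_n^G$ there, and $d\pi$ is an isomorphism on moving parts.

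If $p$ is a node and some element of $G$ exchanges its branches, then that element exchanges the two ends of the neck in each nearby fiber. Its fixed points in each neck are therefore isolated, and all nearby fixed points of $G$ lie in $R$.

Finally, suppose that $p$ is a node whose branches are preserved. By averaging, choose coordinates so that $\pi(x,y,w)=(xy,w)$, with $G$ acting by characters on $x$ and $y$, and linearly on $w$. There are three cases.
\begin{itemize}
\item Both characters are nontrivial. The nearby fixed points have $x=y=0$ and lie in $R$.
\item Both are trivial. The nearby fixed points lie in $\Sigma$, which has a node at $p$. All moving coordinates are among the $w$, so $d\pi$ is an isomorphism on moving parts.
\item Only the character of $x$, say, is trivial. Then $xy$ is a moving coordinate, so it vanishes on $B_n^G$. The nearby fixed points have $y=0$ and lie in $\Sigma$, which is smooth over $B_n^G$ with fiber coordinate $x$. The divisor $\sigma$ is $\{x=0\}$. On moving parts, $d\pi$ is $(\dot y,\dot w)\mapsto(x\dot y,\dot w)$. Its cokernel is the normal line to $\{xy=0\}$ in the base, restricted to $\sigma$, and this is the tensor product of the two tangent lines.
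\end{itemize}
Properness follows because $\Sigma$ and $R$ are closed in a proper family.
\stop

The class $\lambda$ pulls back to the universal curve $T_1\to T_0$. On a component of a holomorphic curve, its degree is the $\omega$-area, plus, if $g>0$, the degree of the pullback of the log canonical bundle of the stabilized domain. These degrees are nonnegative integers, and their sum is $a$.

\begin{lemma}\label{degree drop}
Let $G$ be a nontrivial group of automorphisms of a stable map $u$ of type $(g,k,\beta)$. Then $\lambda$ has degree less than $a$ on the union of the components fixed pointwise by $G$.
\end{lemma}

\pf
Let $C'$ be the union of the other components. It is nonempty and $G$-invariant. Suppose that $\lambda$ has degree zero on $C'$, and let $\Gamma$ be a connected component of $C'$. Then $u$ is constant on $\Gamma$. If $g>0$, $\Gamma$ is also contracted when the domain is stabilized. In either case, $\Gamma$ is a tree of spheres.

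Mark $\Gamma$ with the marked points it contains and the nodes joining it to the rest of the curve. As $u$ is stable, this makes $\Gamma$ a stable genus zero curve. Each of these points is fixed by $G$, because the nodes lie on components fixed pointwise. So $G$ preserves $\Gamma$, and acts on it trivially, since a stable genus zero curve has no automorphisms. This contradicts the definition of $C'$.
\stop

\section{Recovering Gromov--Witten invariants of symplectic manifolds}

Fix an integer $n_0$, and stabilize so that (K3) holds for all $n\leq n_0$. Throughout this section, $n\leq n_0$ until we say otherwise.

Let $G\leq K$ be finite, with centralizer $Z(G)$ and normalizer $N(G)$. The pairs $(x,H)$ in $[T_n/K]$ with $H$ conjugate to $G$ form the orbifold $[T_n^G/N(G)]$. It is covered by $[T_n^G/Z(G)]$ with finite degree $[N(G):Z(G)]$, and Remark \ref{chern remark} applies on this cover.

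Let $F$ be a connected component of $[T_0^G/Z(G)]$ which meets the zero set. Up to conjugacy, there are finitely many such pairs $(G,F)$. Use the following notation.
\begin{itemize}
\item $F_n$ is the preimage of $F$ in $[T_n^G/Z(G)]$. It is the pullback of $B_n^G\to B_0^G$, so Lemma \ref{fixed curve} applies to $F_{n+1}\to F_n$. From now on, $F_1=\Sigma\sqcup R$ denotes the decomposition for $n=0$.
\item $a_F$ is the degree of $\lambda$ on the fibers of $\Sigma\to F$. It is constant because $F$ is connected.
\item $r_F:=r_\gamma$, where $\gamma$ is the type of $F$.
\item $e_F\in H^*_c(F)$ is the pullback by $s$ of the Thom class of $E^G$.
\item $Q\in H^*(F_n)$ is the class which is $Q_\gamma$ from Corollary \ref{both} on each component of type $\gamma$.
\end{itemize}
If $G$ is nontrivial, evaluating at a zero of $s$ in $F$ shows that $r_F\leq r$ by (K3), and that $a_F\in\{0,\dotsc,a-1\}$ by Lemma \ref{degree drop}.

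Let $c_n(F)$ be the pushforward of $\lambda_1\dotsb\lambda_nQ\cap[F_n]$ to the Borel--Moore homology of $F$. The bundle $E$ and section $s$ are pulled back from $T_0$, so equation (\ref{int formula}) for $D_n$ and the projection formula give
\begin{equation}\label{sum over F}
I_n=\sum_{(G,F)}\frac1{[N(G):Z(G)]}\,f_*\left(e_F\cap c_n(F)\right),
\end{equation}
where $f$ is the map to $\Mbar_{g,k}\times X^k$. The class $Qe_F\cap[F_n]$ has dimension $\dim D_0+2n$, while $e_F\cap[F]$ has dimension $\dim D_0+2r_F$. So for every $n$,
\begin{equation}\label{dimension}
c_n(F)\in H^{BM}_{\dim F-2r_F}(F).
\end{equation}

\begin{prop}\label{key}
There are classes $y_t(F)$, independent of $n$, so that
\[c_n(F)=\sum_{t=0}^{r_F}\binom nt a_F^{\,n-t}\,y_t(F).\]
\end{prop}

\pf
We may replace $F$ by a connected finite cover, since this only multiplies the pushforward by the degree. So by Lemma \ref{fixed curve}, assume that the attaching points of $\Sigma\to F$ form disjoint sections $\sigma_1,\dotsc,\sigma_q$.

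Each extra point defines a map $F_n\to F_1=\Sigma\sqcup R$. Let $F_{j,l}\subset F_{j+l}$ be the open and closed subset where the first $j$ extra points map to $R$, and the remaining $l$ map to $\Sigma$. Let $c_{j,l}$ be its contribution to $c_{j+l}(F)$. Permuting the extra points permutes the $\lambda_i$ and preserves orientations. By (K3) and Remark \ref{chern remark}, it also preserves $Q$. Therefore
\begin{equation}\label{binomial}
c_n(F)=\sum_j\binom nj c_{j,n-j}\ .
\end{equation}

Consider $\pi:F_{j,l+1}\to F_{j,l}$. The curve over a point of $F_{j,l}$ is obtained from the corresponding curve over $F$ by inserting trees of spheres which carry extra points. A tree inserted at a point of $\Sigma$ is a stable genus zero curve, and $G$ fixes its marked points and the one or two nodes joining it to the rest of the curve. So $G$ fixes this tree pointwise. Hence the fiber of $\pi$ is the fiber of $\Sigma$ with these trees inserted. In particular, $\lambda_{j+l+1}$ has degree $a_F$ on it, and its attaching points again form $q$ disjoint sections. We also call these $\sigma_\nu$. They map to the original sections $\sigma_\nu$ in $F_1$.

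On $F_{j,l}$, let $\ell_\nu$ and $\ell_\nu'$ be the tangent lines at the $\nu$th attaching point to the fixed branch and to the other branch. The line $\ell'_\nu$ is pulled back from $F$. For $\ell_\nu$, the usual comparison of tangent lines under a forgetful map gives
\begin{equation}\label{comparison}
\ell_\nu=\pi^*\ell_\nu\otimes\mathcal O(-\sigma_\nu)\qquad\text{on }F_{j,l+1}.
\end{equation}
Define $\psi_\nu:=-c_1(\ell_\nu)$, and write $\psi=(\psi_1,\dotsc,\psi_q)$.

\begin{claim}\label{polynomial claim}
There is a polynomial $\Theta_j$ in $q$ variables, with coefficients in $H^*(F_{j,0})$, so that $Q=\Theta_j(\psi)$ on $F_{j,l}$ for every $l$.
\end{claim}

Let $\mathcal V_l$ be the moving part of the tangent bundle along $F_{j,l}$, and let $L_\nu:=\ell_\nu\otimes\ell_\nu'$. By (K3), $\mathcal V_{l+1}-\pi^*\mathcal V_l$ is the moving part of $TB_{j+l+1}-\pi^*TB_{j+l}$. Lemma \ref{fixed curve} and equation (\ref{comparison}) then give, in $G$-equivariant $K$-theory,
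\[\mathcal V_{l+1}-\pi^*\mathcal V_l=\sum_\nu\left(\pi^*L_\nu\otimes\mathcal O(-\sigma_\nu)-\pi^*L_\nu\right)=\sum_\nu\left(L_\nu-\pi^*L_\nu\right).\]
So $\mathcal V_l-\sum_\nu L_\nu$ is pulled back from $F_{j,0}$. So is $E$. The ranks of the multiplicity bundles are therefore the same as on the underlying component of $F_{j,0}$. Their Chern classes are polynomials, independent of $l$, in the classes $c_1(L_\nu)=c_1(\ell_\nu')-\psi_\nu$, with coefficients from $F_{j,0}$. Claim \ref{polynomial claim} now follows from Remark \ref{chern remark}.

\medskip

Let $\delta_\nu$ be the operator on polynomials, linear over the coefficients, which lowers the exponent of the $\nu$th variable in each monomial by one, and kills monomials in which that exponent is zero. Define
\[\delta:=\sum_\nu(\sigma_\nu^*\lambda)\,\delta_\nu\ ,\]
where $\sigma_\nu^*\lambda\in H^2(F)$.

\begin{claim}\label{divisor claim}
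For any polynomial $\Theta$ with coefficients in $H^*(F_{j,0})$,
\[\pi_*\left(\lambda_{j+l+1}\Theta(\psi)\cap[F_{j,l+1}]\right)=\left((a_F+\delta)\Theta\right)(\psi)\cap[F_{j,l}].\]
\end{claim}

By equation (\ref{comparison}), $\psi_\nu=\pi^*\psi_\nu+[\sigma_\nu]$ on $F_{j,l+1}$. The normal bundle of $\sigma_\nu$ is $\pi^*\ell_\nu$, so $\psi_\nu[\sigma_\nu]=0$. As the sections are disjoint, it follows that
\[\Theta(\psi)=\pi^*\left(\Theta(\psi)\right)+\sum_\nu[\sigma_\nu]\,\pi^*\left((\delta_\nu\Theta)(\psi)\right).\]
Multiply by $\lambda_{j+l+1}$ and push forward. The first term is multiplied by the fiber degree $a_F$, and the $\nu$th term by $\sigma_\nu^*\lambda$. This proves Claim \ref{divisor claim}.

\medskip

The classes $\lambda_1,\dotsc,\lambda_{j+l}$ are pulled back from $F_{j,l}$, so we may apply Claim \ref{divisor claim} repeatedly to get
\begin{equation}\label{cjl}
c_{j,l}=\sum_i\binom li a_F^{\,l-i}\,x_{j,i}\ ,
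\end{equation}
where $x_{j,i}$ is the pushforward to $F$ of
\[\lambda_1\dotsb\lambda_j\,(\delta^i\Theta_j)(\psi)\cap[F_{j,0}].\]

\begin{claim}\label{vanishing claim}
If $i+j>r_F$, then $x_{j,i}=0$.
\end{claim}

The map $F_{j,0}\to F$ factors through the $j$-fold fiber product $R^j$ of $R$ over $F$. (Set $R^0=F$.) As $R^j\to F$ is proper with finite fibers, $R^j$ has dimension at most $\dim F$, and its Borel--Moore homology vanishes above that degree.

The classes $\lambda_1,\dotsc,\lambda_j$ are pulled back from $R^j$, and each term of $\delta^i\Theta_j$ contains $i$ factors $\sigma_\nu^*\lambda$ pulled back from $F$. By the projection formula, $x_{j,i}$ is a sum of pushforwards of classes $\eta\cap\zeta$, with $\eta\in H^{2(i+j)}(R^j)$ and $\zeta\in H^{BM}_*(R^j)$. The operator $\delta$ preserves total degree, so $x_{j,i}$ has the dimension given in (\ref{dimension}). Therefore $\zeta$ has dimension $\dim F-2r_F+2(i+j)>\dim F$, and is zero. This proves Claim \ref{vanishing claim}.

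\medskip

Substitute equation (\ref{cjl}) into equation (\ref{binomial}), and use $\binom nj\binom{n-j}{i}=\binom n{i+j}\binom{i+j}{j}$. The result is the required formula, with
\[y_t(F):=\sum_{i+j=t}\binom tj x_{j,i}\ ,\]
which vanishes for $t>r_F$ by Claim \ref{vanishing claim}.
\stop

\noindent\emph{Proof of Theorem \ref{main}: }
When $G$ is trivial, $Q=1$ and $\Sigma$ is the whole universal curve, so $c_n(F)=a^n[F]$. These terms of equation (\ref{sum over F}) add up to $a^n\GW_{g,k,\beta}$. When $G$ is nontrivial, $0\leq a_F<a$ and $r_F\leq r$. So Proposition \ref{key} gives equation (\ref{expansion}) for all $n\leq n_0$, with only the values $b=a_F$ contributing.

So far the classes $y_{b,t}$ might depend on $n_0$. However, the sequences $\binom ntb^{n-t}$, for $t\leq r$ and $b$ among the $a_F$, are a basis for the solutions of the linear recurrence with characteristic polynomial $\prod_b(x-b)^{r+1}$. Each instance of this recurrence involves finitely many $n$, and $n_0$ was arbitrary. So $I_n-a^n\GW_{g,k,\beta}$ satisfies the recurrence for all $n$, and equation (\ref{expansion}) holds for all $n$ with fixed $y_{b,t}$.

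The limit formula follows because $b<a$. For equation (\ref{finite}), let $p(x)=\sum_np_nx^n$. Then
\[\sum_np_n\binom ntb^{n-t}=\frac{p^{(t)}(b)}{t!}=0\]
for $0\leq b<a$ and $t\leq r$, while $\sum_np_na^n=p(a)=(a!)^{r+1}$.
\stop

Equation (\ref{genus0}) is the limit formula for $g=0$, paired with $\alpha_1\times\dotsb\times\alpha_k$.

\section{Consequences and remaining questions}

\subsection{Denominators}
In genus zero, each $I_n$ comes from an integral homology class. So equation (\ref{finite}) shows that $(\omega(\beta)!)^{r+1}\,\GW_{0,k,\beta}$ is integral for every compact symplectic manifold with $[\omega]$ integral.

\subsection{Curves with automorphisms}
Theorem \ref{decomposition} applies to natural classes of any degree. So each class $\iota_*[D_\gamma]^\itg$, counting curves with a given isotropy type, is also given rationally by a universal formula in the virtual classes of fixed loci. The proof determines the coefficients recursively from the test objects $D_{\gamma,\mu}$, but does not give them in closed form.

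\subsection{The converse}
We have not proved that the Gromov--Witten classes and Chern classes of $X$ determine the classes $\FO$ modulo torsion. By equation (\ref{int formula}), this would follow from expressing the twisted virtual classes of the fixed loci in terms of Gromov--Witten classes of the quotient curves. That requires a comparison between the charts of different moduli spaces, and an index theorem for families of nodal curves, neither of which is attempted here. Our methods are rational, and say nothing about the torsion in $\FO$.

\subsection{Primary invariants in higher genus}
In genus zero, equation (\ref{genus0}) uses only insertions from $X$. In higher genus, the class $\psi_{k+1}$ is needed in Lemma \ref{degree drop}, because a component of positive genus on which the map is constant may have automorphisms. We do not know whether the integer invariants with insertions only from $X$ determine the corresponding Gromov--Witten invariants when $g>0$.

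\end{document}
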